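\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Abelian varieties that are not direct factors of Jacobians]{Complete families of abelian varieties that are not direct factors of Jacobians}
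\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the integral Hodge conjecture fails for the very general member of a large class of Shimura families of abelian varieties of unitary type. The class includes families over compact Shimura varieties, which have no degenerate fibres. The proof rests on a $2$-adic obstruction that also applies over number fields. There it shows that, under explicit conditions on the Galois action, the integral Hodge conjecture can hold only if the Griffiths group has positive rank. This applies to the intermediate Jacobians of a Zariski dense set of cubic threefolds over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a CM field. By a \emph{unitary family} for $E$ we mean a connected component $S$ of the complex moduli space of principally polarized abelian varieties $(A,\theta)$ of dimension $g$, with level $3$ structure and with an action of $\OO_E$ on which the Rosati involution is complex conjugation. For an embedding $\tau\colon E\to\C$, let $a_\tau$ be the multiplicity of $\tau$ in $\Lie A$. We prove the following.

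\begin{theorem}\label{thm:main}
Let $E$ be a CM field with a prime $\fp$ such that $E_\fp=\Q_2$. Let $S$ be a unitary family for $E$ such that $a_\tau\geq2$ and $a_{\bar\tau}\geq3$ for some $\tau$. If $(A,\theta)$ is a very general member of $S$, then no odd multiple of
\[
\theta^2/2\in H^4(A,\Z)\qquad\text{or of}\qquad \theta^{g-1}/(g-1)!\in H^{2g-2}(A,\Z)
\]
is algebraic.
\end{theorem}

By \cite{BGF,Voi22}, the class $\theta^{g-1}/(g-1)!$ is algebraic precisely when $A\times B$ is a product of Jacobians for some abelian variety $B$. For a very general principally polarized $A$ of dimension at least four, de Gaay Fortman and Schreieder \cite{GFS} ruled out many choices of $B$. Engel, de Gaay Fortman and Schreieder \cite{EGFS} then ruled out all of them, and so disproved the integral Hodge conjecture for abelian varieties; see \cite{ES} for a quantitative refinement. The obstruction in \cite{EGFS,ES} is read off from the matroid of vanishing cycles of a degeneration in many variables.

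Theorem \ref{thm:main} does not require $A$ to degenerate. If $a_{\tau'}=0$ for some embedding $\tau'$, then $S$ is projective and there are no vanishing cycles at all.

\begin{corollary}\label{cor:factor}
Let $A$ be as in Theorem \ref{thm:main} and let $B$ be any abelian variety. Then there is no isogeny of odd degree from $A\times B$ to a product of Jacobians. In particular, $\mathcal A_{10}$ contains a six-dimensional complete special subvariety whose very general member is not a direct factor of a product of Jacobians.
\end{corollary}

The Coleman--Oort conjecture, for which we refer to \cite{GFS,Chen}, predicts that in large dimension the general member of a positive-dimensional special subvariety is not a Jacobian. Corollary \ref{cor:factor} is an analogue for direct factors, in which nothing is assumed about the complement $B$ or the genus of the curves. For $E=\Q(\sqrt{-7})$, the theorem also covers a six-dimensional family of abelian fivefolds and a family of abelian sixfolds of Weil type.

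Our obstruction makes sense for a single abelian variety over a number field. We call a quadratic form on $A[2]$ \emph{odd} if it refines the Weil pairing and has Arf invariant one.

\begin{theorem}\label{thm:numberfield}
Let $(A,\theta)$ be a principally polarized abelian variety of dimension $g\geq3$ over a number field $K$. Assume the following.
\begin{enumerate}
\item The image of the $2$-adic Galois representation contains the stabilizer in $\Sp_{2g}(\Z_2)$ of an odd quadratic form.
\item Either $A$ has potentially totally multiplicative reduction at a place of odd residue characteristic, or it has potentially good ordinary reduction at a place above $2$.
\end{enumerate}
If the class of $z\in\CH^2(A_{\bar\Q})$ is an odd multiple of $\theta^2/2$, then $z-[-1]^*z$ has infinite order modulo algebraic equivalence. Consequently, either the integral Hodge conjecture for curve classes fails on $A_\C$, or the Griffiths group of codimension two cycles on $A_{\bar\Q}$ has positive rank.
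\end{theorem}

In particular, no symmetric cycle on such an abelian variety represents an odd multiple of $\theta^2/2$.

\begin{corollary}\label{cor:cubic}
There is a Zariski dense set of smooth cubic threefolds $X$ over $\Q$ with the following property. If $X_\C$ is stably rational, then the intermediate Jacobian of $X$ carries a homologically trivial cycle of codimension two that has infinite order modulo algebraic equivalence.
\end{corollary}

\begin{remark}
These results fall short of a counterexample to the integral Hodge conjecture over $\bar\Q$. The second alternative in Theorem \ref{thm:numberfield} holds whenever $A$ is a Jacobian, and we cannot exclude it for any $A$ that satisfies the hypotheses.
\end{remark}

\subsection{Outline of the argument}
Let $T$ be the $2$-adic Tate module of $A$, and suppose that $z$ represents an odd multiple of $\theta^2/2$. The Galois elements that act on $T$ by scalars preserve every sublattice. This allows us to restrict the arithmetic cycle class of $z$ to any sublattice of rank three, and we obtain a function $c_z$ on the primitive decomposable elements of $\bigwedge^3T$. In Section \ref{sec:invariant} we show that $c_z$ is linear up to an explicit term of order two.

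In Section \ref{sec:local} we consider a sublattice on which the group scheme $A[2^\infty]$ becomes multiplicative at some place. If the relevant Abel--Jacobi classes are torsion, then all Galois conjugates of $z$ have the same invariant on it. Hence $c_z$ is constant on the Galois orbit of this sublattice. In Section \ref{sec:criterion}, a relation among three elements of the orbit shows that the constant is $0$, and a relation among seven elements shows that it is $1/2$.

So some Abel--Jacobi class has infinite order. This gives Theorem \ref{thm:numberfield}. For Theorem \ref{thm:main}, we show in Section \ref{sec:normal} that no such class exists on the generic member of $S$.

\subsection{Conventions}
Until Section \ref{sec:normal}, $K\subset\C$ is a finitely generated field and $(A,\theta)$ is a principally polarized abelian variety over $K$. The letter $K'$ denotes a finite extension of $K$ in $\bar K\subset\C$. We write $G_K$ for the Galois group, $\rho\colon G_K\to\GL(T)$ for its action on $T$, and $\chi$ for the $2$-adic cyclotomic character. We fix a generator of $\Z_2(1)$, so that $\theta$ is a unimodular alternating form on $T$. Cohomology with $\Z_2$-coefficients means the inverse limit of the groups with $\Z/2^n$-coefficients. By specialization, $A_{\bar K}$ and $A_\C$ have the same algebraic cohomology classes.

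\subsection{Acknowledgements}
The idea of detecting torsion Abel--Jacobi classes by specializing to a place above the prime in question is due to Bloch and Esnault \cite{BE}. The use of iterated residues on Tate curves goes back to Gabber's appendix to \cite{CT}. Section \ref{sec:local} adapts these two arguments. Section \ref{sec:normal} follows the infinitesimal method of Green and Voisin \cite{Green}; see also \cite{Nori}.

\section{Preliminaries}

This section recalls the facts on cycle classes that we need.

\subsection{Minimal classes}

\begin{lemma}\label{lem:minimal}
Let $g\geq 3$. If $m\,\theta^{g-1}/(g-1)!$ is algebraic, then so is $m^{g-2}\theta^2/2$.
\end{lemma}

\begin{proof}
By \cite{MP}, cycles of positive dimension admit divided powers for the Pontryagin product. The $(g-2)$-th Pontryagin power of $\theta^{g-1}/(g-1)!$ is $(g-2)!\cdot\theta^2/2$, and the cohomology of $A$ is torsion-free.
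\end{proof}

\subsection{Abel--Jacobi classes}\label{subsec:AJ}
We identify $H^3(A_{\bar K},\Z_2(2))$ with $\Hom(\bigwedge^3T,\Z_2)$. The Galois action becomes
\begin{equation}\label{eq:action}
(\sigma m)(\omega)=\chi(\sigma)^2\,m(\sigma^{-1}\omega).
\end{equation}
Let $\delta$ be a homologically trivial cycle of codimension two, defined over $K'$, and let $U$ be the complement of its support. By purity, $H^3(A_{\bar K},\Z_2(2))$ injects into $H^3(U_{\bar K},\Z_2(2))$. The latter group contains a class $e$ with residue $\delta$, and
\begin{equation}\label{eq:cocycle}
\nu_\delta(\sigma)=\sigma e-e,\qquad\sigma\in G_{K'},
\end{equation}
is a cocycle with values in the former. Its class is the $2$-adic Abel--Jacobi invariant of $\delta$. Up to a universal sign, it equals the image of the cycle class of $\delta$ under the Hochschild--Serre spectral sequence \cite[\S9]{Jan}.

\begin{definition}
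Let $W\subset\bigwedge^3T\otimes\Q_2$ be a $G_K$-stable subspace, and let $G_K$ act on $W^\vee$ by \eqref{eq:action}. We call $\delta$ \emph{$W$-trivial} if, after enlarging $K'$, there is $m\in W^\vee$ such that $\nu_\delta(\sigma)|_W=\sigma m-m$ for all $\sigma\in G_{K'}$.
\end{definition}

The $W$-trivial cycles form a saturated $G_K$-stable subgroup of the homologically trivial classes in $\CH^2(A_{\bar K})$. It contains all such classes that are fixed by $[-1]^*$, because $[-1]$ acts on $H^3$ by $-1$.

\subsection{Homotheties}
Let $H\subset G_K$ be the closed normal subgroup of elements that act on $T$ by a scalar in $1+4\Z_2$, and let $\lambda\colon H\to1+4\Z_2$ be the resulting character. The image of $\lambda$ is open. For number fields this is Bogomolov's theorem \cite{Bog}, and the general case follows by specializing $A$ to a closed point. Write $\Z_2\langle i\rangle$ for $\Z_2$ with $H$ acting by $\lambda^i$. Since $\chi|_H=\lambda^2$, we have $\Z_2(2)|_H=\Z_2\langle4\rangle$. Put
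\[
J=\varinjlim_{K'}H^1(H\cap G_{K'},\Z_2\langle1\rangle).
\]
For $m\in\Q_2$, the function $h\mapsto(\lambda(h)-1)m$ is a $\Z_2$-valued cocycle on a small enough open subgroup of $H$. As $\lambda$ is non-trivial on every open subgroup, this defines an isomorphism
\[
\iota\colon\Q_2/\Z_2\xrightarrow{\ \sim\ }J_{\mathrm{tors}}.
\]
The group $G_K$ acts on $J$ by $(\sigma\cdot c)(h)=c(\sigma^{-1}h\sigma)$, and it fixes $J_{\mathrm{tors}}$ pointwise.

\section{Restricting cycle classes to lattices of rank three}\label{sec:invariant}

In this section we define the function $c_z$ and measure how far it is from being linear.

Abelian varieties are $K(\pi,1)$ spaces, so the zero section gives an identification
\[
H^4(A_{K'},\Z_2(2))=H^4(T\rtimes G_{K'},\Z_2(2)).
\]
Let $z\in\CH^2(A_{K'})$ and $H'=H\cap G_{K'}$. A triple $t=(t_1,t_2,t_3)\in T^3$ defines a homomorphism $\Z_2^3\rtimes H'\to T\rtimes G_{K'}$, where $H'$ acts on $\Z_2^3$ by $\lambda$. Since $H^4(\Z_2^3,\Z/2^n)=0$, the Hochschild--Serre spectral sequence yields a map
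\begin{equation}\label{eq:edge}
H^4(\Z_2^3\rtimes H',\Z_2\langle4\rangle)\longrightarrow H^1\big(H',H^3(\Z_2^3,\Z_2\langle4\rangle)\big)=H^1(H',\Z_2\langle1\rangle).
\end{equation}
We define $c_z(t)\in J$ by pulling back the cycle class of $z$ along $t$ and applying \eqref{eq:edge}. This is additive in $z$.

\begin{lemma}\label{lem:formal}
The following hold.
\begin{enumerate}
\item\label{it:det} We have $c_z(t\gamma)=\det(\gamma)\,c_z(t)$ for $\gamma\in\GL_3(\Z_2)$, and $c_{[-1]^*z}(t)=-c_z(t)$.
\item\label{it:galois} If $\sigma\in G_K$ satisfies $\chi(\sigma)=1$, then $c_{\sigma z}(\sigma t)=\sigma\cdot c_z(t)$.
\item\label{it:AJ} Let $\delta$ be $W$-trivial, with $\nu_\delta(\sigma)|_W=\sigma m-m$. If $\omega=t_1\wedge t_2\wedge t_3$ lies in $W$, then $c_\delta(t)=\pm\iota(m(\omega))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $\gamma$ defines an automorphism of $\Z_2^3\rtimes H'$ that acts on $H^3(\Z_2^3)$ by $\det(\gamma)$. Since $c_{[-1]^*z}(t)=c_z(-t)$, this proves \eqref{it:det}. Item \eqref{it:galois} is transport of structure. For \eqref{it:AJ}, naturality of the spectral sequence shows that $\pm c_\delta(t)$ is the class of $h\mapsto\nu_\delta(h)(\omega)$. By \eqref{eq:action}, this value is $(\lambda(h)-1)m(\omega)$.
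\end{proof}

We call $t$ \emph{primitive} if it is part of a basis of $T$. In that case item \eqref{it:det} shows that $c_z(t)$ depends only on $\omega=t_1\wedge t_2\wedge t_3$, and we also denote it by $c_z(\omega)$.

Fix a symplectic basis $e_1,f_1,\dots,e_g,f_g$ of $T$, with dual basis $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$. Define
\[
\phi(t)=\sum_{i<j}\ \sum_{r}\alpha_i(t_{r(1)})\,\beta_i(t_{r(2)})\,\alpha_j(t_{r(3)})\,\beta_j(t_{r(4)})\ \in\ \Z/2,
\]
where $r$ runs over the surjections $\{1,2,3,4\}\to\{1,2,3\}$.

\begin{proposition}\label{prop:quadratic}
Suppose that the class of $z$ is an odd multiple of $\theta^2/2$. Then there is a $\Z_2$-linear map $\ell\colon\bigwedge^3T\to J$ such that
\[
c_z(t)=\ell(t_1\wedge t_2\wedge t_3)+\phi(t)\cdot\iota(1/2)\qquad\text{for all }t\in T^3.
\]
\end{proposition}

\begin{proof}
A linear form $\alpha$ on $T$ gives the cocycle $(x,h)\mapsto\alpha(x)$, and hence a class in $H^1(T\rtimes H',\Z_2\langle1\rangle)$, which we denote by the same letter. Let $[z]=u\,\theta^2/2$ with $u$ odd. The cycle class of $z$ and the cup product
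\[
\Phi=u\sum_{i<j}\alpha_i\beta_i\alpha_j\beta_j\in H^4(T\rtimes H',\Z_2\langle4\rangle)
\]
have the same restriction to $T$. Their difference therefore defines an element of $H^1(H',H^3(T,\Z_2\langle4\rangle))$, whose contribution to $c_z(t)$ is linear in $t_1\wedge t_2\wedge t_3$. It remains to compute the image of $t^*\Phi$ under \eqref{eq:edge}.

Let $\varepsilon_1,\varepsilon_2,\varepsilon_3\in H^1(\Z_2^3\rtimes H',\Z_2\langle1\rangle)$ be the coordinate classes, so that $t^*\alpha=\sum_k\alpha(t_k)\varepsilon_k$. Let $\eta$ be the class of the cocycle $h\mapsto(\lambda(h)-1)/2$. It has order two and represents $\iota(1/2)$. We claim that
\begin{equation}\label{eq:square}
\varepsilon_k^2=\eta\,\varepsilon_k.
\end{equation}
Consider the cochain $b(x,h)=x_k(x_k-1)/2$ with values in $\Z_2\langle2\rangle$. Writing $\lambda=\lambda(h)$, its coboundary at $((x,h),(x',h'))$ is
\[
\lambda^2\binom{x_k'}2-\binom{x_k+\lambda x_k'}2+\binom{x_k}2=-x_k\cdot\lambda x_k'-\frac{\lambda-1}2\cdot\lambda x_k'.
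\]
The right-hand side represents $-\varepsilon_k^2-\eta\varepsilon_k$, which proves \eqref{eq:square}.

Now expand $t^*\Phi$ into monomials of degree four in the $\varepsilon_k$. By \eqref{eq:square}, a monomial that involves all three classes equals $\eta\,\varepsilon_1\varepsilon_2\varepsilon_3$, and \eqref{eq:edge} sends it to $\eta$. Every other monomial is divisible by $\eta^2$, so \eqref{eq:edge} sends it to zero. Thus $t^*\Phi$ maps to $u\phi(t)\eta=\phi(t)\eta$.
\end{proof}

\section{Multiplicative lattices and Abel--Jacobi classes}\label{sec:local}

Our aim in this section is a vanishing result for the invariants $c_\delta(t)$ of $W$-trivial cycles.

Let $v$ be a discrete valuation of $K$, with a fixed extension to $\bar K$, and let $\bar k$ be the residue field of that extension. Assume that, over a finite extension of $K$, one of the following holds.
\begin{enumerate}[label=(\alph*)]
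\item\label{case:a} The residue field is finite of odd characteristic, and $A$ has split totally multiplicative reduction.
\item\label{case:b} The residue characteristic is $2$, and $A$ has good reduction.
\end{enumerate}
Let $\mathcal A$ be the identity component of the N\'eron model over this extension, and let $A_0$ be its special fibre over $\bar k$. In case \ref{case:a}, let $N\subset T$ be the Tate module of the torus $A_0$. In case \ref{case:b}, let $N\subset T$ be the Tate module of the maximal multiplicative subgroup of $\mathcal A[2^\infty]$ over the strict henselization. We call any $N$ obtained in this way a \emph{multiplicative lattice}.

The lattice $N$ is saturated. Every $G_{K'}$ contains an element $\sigma$ that acts on $N$ by $\chi(\sigma)\neq1$. In case \ref{case:a} we take $\sigma$ in the decomposition group, and in case \ref{case:b} we take it in the inertia group. As $\sigma$ multiplies the alternating form by $\chi(\sigma)$, the lattice $N$ is isotropic.

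\begin{proposition}\label{prop:local}
Let $t$ be a primitive triple in a multiplicative lattice $N$, and suppose that $\omega=t_1\wedge t_2\wedge t_3$ lies in $W$. Then $c_\delta(t)=0$ for every $W$-trivial cycle $\delta$.
\end{proposition}

\begin{proof}
Choose $K'$ so large that $\mathcal A$ is defined over it, the torus in case \ref{case:a} is split, and $\nu_\delta|_W$ is the coboundary of some $m\in W^\vee$. By Lemma \ref{lem:formal}\eqref{it:AJ}, we have to show that $m(\omega)\in\Z_2$. Take $\sigma\in G_{K'}$ as above, and let $n$ be the $2$-adic valuation of $\chi(\sigma)-1$. By \eqref{eq:action},
\[
\nu_\delta(\sigma)(\omega)=(\chi(\sigma)^{-1}-1)\,m(\omega).
\]
It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\nu_\delta(\sigma)(\omega)\equiv0\pmod{2^n}.
\end{equation}
Since $\sigma$ acts trivially on $\mu_{2^n}$, we may ignore Tate twists modulo $2^n$.

Put $F=\bar K(A)$ and $\kappa=\bar k(A_0)$. The generic point of $A_0$ defines a valuation $w$ on $F$ with residue field $\kappa$ and with the same value group as $\bar K$. For $f\in F^*$, rescale $f$ by a constant so that $w(f)=0$, and let $\bar f$ be its residue. As $\bar k^*$ is divisible, this gives a homomorphism $F^*/2^n\to\kappa^*/2^n$. It respects the Steinberg relation, as one sees by distinguishing the cases $w(f)>0$, $w(1-f)>0$, $w(f)<0$ and $w(f)=w(1-f)=0$. By the norm residue isomorphism \cite{Voe}, we obtain a $\sigma$-equivariant map
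\[
s\colon H^3(F,\Z/2^n)=K_3^M(F)/2^n\longrightarrow K_3^M(\kappa)/2^n.
\]
By \eqref{eq:cocycle}, we have
\begin{equation}\label{eq:sp}
s(\nu_\delta(\sigma))=\sigma s(e)-s(e).
\end{equation}
We compute $s$ on $H^3(A_{\bar K},\Z/2^n)=\bigwedge^3\Hom(T,\mu_{2^n})$. For $x\in\Hom(T,\mu_{2^n})$, let $f_x\in F^*$ represent its Kummer class, normalized so that $w(f_x)=0$.

\emph{Case \ref{case:a}.} We have $[2^n]^*f_x=y^{2^n}$, where translation by $P\in A[2^n]$ multiplies $y$ by $x(P)$. The points of $N/2^n$ extend to sections of $\mathcal A$ and reduce bijectively to $A_0[2^n]$. Hence $\bar y$ transforms under $A_0[2^n]$ by $x|_N$. It follows that, up to $2^n$-th powers, $\bar f_x$ is a character of the torus $A_0$ that restricts to $x|_N$ on $A_0[2^n]$.

Choose coordinates $y_1,\dots,y_g$ on the split torus, and let $n_1,\dots,n_g$ be the dual basis of $N$. For $i<j<k$, the iterated tame symbol along $y_i=0$, $y_j=0$ and $y_k=0$ is a $\sigma$-invariant homomorphism $\partial\colon K_3^M(\kappa)\to\Z$. By the description of $\bar f_x$, the map $\partial\circ s$ restricts on $H^3(A_{\bar K},\Z/2^n)$ to evaluation at $\pm n_i\wedge n_j\wedge n_k$. Applying $\partial$ to \eqref{eq:sp} shows that $\nu_\delta(\sigma)$ vanishes modulo $2^n$ on $\bigwedge^3N$. This gives \eqref{eq:goal}.

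\emph{Case \ref{case:b}.} Here $\sigma$ acts trivially on $\kappa$, so $s(\nu_\delta(\sigma))=0$ by \eqref{eq:sp}. By Cartier duality, the restriction $\Hom(T,\mu_{2^n})\to\Hom(N,\mu_{2^n})$ is the reduction map
\[
\Pic(A_{\bar K})[2^n]\longrightarrow\Pic(A_0)[2^n].
\]
The divisor of $\bar f_x$ is $2^nD$, where $D$ represents the reduction of $x$. In particular, $\bar f_x$ is a $2^n$-th power if $x|_N=0$. Thus, on $H^3(A_{\bar K},\Z/2^n)$, the map $s$ factors through a map
\[
s_n\colon\textstyle\bigwedge^3\Hom(N,\mu_{2^n})\longrightarrow K_3^M(\kappa)/2^n.
\]
These maps exist for all $n$ and are compatible. To prove \eqref{eq:goal}, it is enough to show that they are injective.

For $n=1$, the assignment $x\mapsto d\log\bar f_x$ identifies $\Pic(A_0)[2]$ with the group of regular one-forms fixed by the Cartier operator. It therefore sends an $\F_2$-basis to forms that are linearly independent over $\bar k$. These forms are translation invariant, so their triple wedge products are linearly independent in $\Omega^3_\kappa$. Hence $d\log\circ s_1$ is injective. By Izhboldin's theorem \cite{Izh}, the Milnor $K$-groups of a field of characteristic $2$ have no $2$-torsion. So if $s_n(2^jy)=0$ with $j<n$, then $s_n(y)$ is divisible by $2$, and $y$ is divisible by $2$ because $s_1$ is injective. This shows that $s_n$ is injective.
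\end{proof}

\section{Two relations among trivectors}\label{sec:criterion}

We now combine the previous two sections into the criterion from which both theorems follow.

Fix a symplectic basis of $T$ as before. For a non-zero $\xi\in\{0,1\}^3$, put
\[
\omega_\xi=(\xi_1\,e_2\wedge e_3+\xi_2\,e_3\wedge e_1+\xi_3\,e_1\wedge e_2)\wedge(\xi_1f_1+\xi_2f_2+\xi_3f_3).
\]
The first factor equals $u\wedge u'$ for a basis $u,u'$ of the kernel of $\sum\xi_i\alpha_i$ on $\langle e_1,e_2,e_3\rangle$. Hence $\omega_\xi$ is the wedge product of the primitive isotropic triple $t_\xi=(u,u',\sum\xi_if_i)$.

\begin{theorem}\label{thm:criterion}
Let $\omega_0$ be the wedge product of a primitive triple in a multiplicative lattice, and let $W\subset\bigwedge^3T\otimes\Q_2$ be a $G_K$-stable subspace containing $\omega_0$. Put $\Gamma=\rho(G_K)\cap\Sp(T)$. Assume that the orbit $\Gamma\omega_0$ contains
\begin{enumerate}[label=(\roman*)]
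\item\label{it:seven} the seven trivectors $\omega_\xi$, and
\item\label{it:three} the trivectors $e_1\wedge e_2\wedge x$, $e_1\wedge e_2\wedge y$ and $e_1\wedge e_2\wedge(x+y)$, for some $x,y\in\langle e_i,f_i\mid i\geq3\rangle$.
\end{enumerate}
If the class of $z\in\CH^2(A_{\bar K})$ is an odd multiple of $\theta^2/2$, then $z-[-1]^*z$ is not $W$-trivial.
\end{theorem}

\begin{proof}
Put $z^\pm=z\pm[-1]^*z$ and suppose that $z^-$ is $W$-trivial. Let $c=c_z(\omega_0)$. By Lemma \ref{lem:formal}\eqref{it:det} and Proposition \ref{prop:local}, we have $2c=c_{z^-}(\omega_0)=0$. In particular, $G_K$ fixes $c$.

Let $\sigma\in G_K$ satisfy $\chi(\sigma)=1$. The cycle $\sigma z-z$ is homologically trivial, and
\[
2(\sigma z-z)=(\sigma z^+-z^+)+(\sigma z^--z^-).
\]
The first summand is symmetric and homologically trivial, hence $W$-trivial. The second is $W$-trivial by assumption. Thus $\sigma z-z$ is $W$-trivial, and Proposition \ref{prop:local} gives $c_{\sigma z}(\omega_0)=c$. By Lemma \ref{lem:formal}\eqref{it:galois}, we get $c_z(\sigma^{-1}\omega_0)=\sigma^{-1}\cdot c=c$. We have shown that
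\begin{equation}\label{eq:constant}
c_z(\omega)=c\qquad\text{for all }\omega\in\Gamma\omega_0.
\end{equation}

Consider first the triples in \ref{it:three}. In a non-zero term of $\phi(e_1,e_2,x)$, some linear form is evaluated on $e_1$ and some other on $e_2$, which forces $(i,j)=(1,2)$. But $\alpha_1,\beta_1,\alpha_2,\beta_2$ all vanish on $x$. Hence $\phi(e_1,e_2,x)=0$, and the same holds for $y$ and $x+y$. Proposition \ref{prop:quadratic} and \eqref{eq:constant} now give $c+c=c$, so that $c=0$.

Next, consider the triples $t_\xi$. The forms $\alpha_i$ vanish on the third vector and the forms $\beta_i$ vanish on the first two. Therefore
\[
\phi(t_\xi)=\sum_{i<j\leq3}\xi_i\xi_j\big(\alpha_i(u)\alpha_j(u')+\alpha_j(u)\alpha_i(u')\big)=3\,\xi_1\xi_2\xi_3\quad\text{in }\Z/2.
\]
This is non-zero exactly for $\xi=(1,1,1)$. On the other hand, $\omega_\xi$ is a homogeneous quadratic function of $\xi$, so that
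\[
\sum_{\xi\neq0}(-1)^{\xi_1+\xi_2+\xi_3}\,\omega_\xi=0.
\]
By Proposition \ref{prop:quadratic}, the corresponding alternating sum of the $c_z(\omega_\xi)$ equals $\iota(1/2)\neq0$. This contradicts \eqref{eq:constant}, as $c=0$.
\end{proof}

\section{Normal functions on unitary families}\label{sec:normal}

Let $E$, $\fp$, $S$ and $\tau$ be as in Theorem \ref{thm:main}. Put $a=a_\tau$, $b=a_{\bar\tau}$ and $n=a+b$. In this section we exhibit a subspace $W$ for which all homologically trivial cycles on the generic member of $S$ are $W$-trivial.

Choose a number field $k\subset\C$ over which $S$ and its universal family, with the action of $\OO_E$, are defined. Let $K=k(S)$ and let $A$ be the generic fibre. The Tate module is the direct sum of its parts $T_{\mathfrak q}$ for the primes $\mathfrak q\mid2$ of $E$. Since $E_\fp=\Q_2$, we have $\fp\neq\bar\fp$. The lattices $T_\fp$ and $T_{\bar\fp}$ have rank $n$, are isotropic, and are dual to each other under $\theta$. Define
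\begin{equation}\label{eq:W}
W=\ker\big(\textstyle\bigwedge^2T_\fp\otimes T_{\bar\fp}\longrightarrow T_\fp\big)\otimes\Q_2\ \subset\ \bigwedge^3T\otimes\Q_2,
\end{equation}
where the map is contraction with $\theta$. This subspace is $G_K$-stable.

The variety $S$ is the quotient of a product of Hermitian symmetric domains by the level $3$ congruence subgroup of the unitary group of the lattice $H_1(A_\C,\Z)$. The special unitary group is simply connected and is non-compact at $\tau$. By strong approximation,
\begin{equation}\label{eq:monodromy}
\text{the closure of the geometric monodromy group contains }\SL(T_\fp).
\end{equation}

\begin{proposition}\label{prop:normal}
Every homologically trivial cycle $\delta\in\CH^2(A_{\bar K})$ is $W$-trivial.
\end{proposition}

\begin{proof}
After enlarging $k$, we can spread out $\delta$ over a geometrically connected variety $S'$ that is \'etale over $S$. The class of $\nu_\delta$ then comes from the arithmetic fundamental group of $S'$. By \eqref{eq:monodromy}, the geometric fundamental group has no invariants in $W^\vee$. By the inflation-restriction sequence, it suffices to prove that the class of $\nu_\delta|_W$ vanishes on the geometric fundamental group. There $\nu_\delta$ is given by the topological class
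\[
[\nu]\in H^1\big(\pi_1(S'(\C)),H^3(A_\C,\Z)\big)
\]
of the normal function $\nu$ associated to $\delta$.

The construction \eqref{eq:W} can be carried out over $E$. To this end, use the two summands of $H_1(A_\C,\Q)\otimes E$ on which $E$ acts by the identity and by complex conjugation. This gives a monodromy representation $W_E$ with $W_E\otimes_EE_\fp=W$. So it is enough to prove that $[\nu]$ vanishes in the quotient local system $\mathbb W=(W_E\otimes_{E,\tau}\C)^\vee$.

Let $(\mathcal W,\nabla,F^\bullet)$ be the associated filtered flat bundle, viewed as a quotient of the bundle with fibres $H^3(\C(2))$. At a point of $S'$, let $V$ be the $\tau$-eigenspace in $H^1(\C)$, so that $\dim V^{1,0}=a$ and $\dim V^{0,1}=b$. Choose a basis of $V$ that begins with a basis of $V^{0,1}$ and ends with a basis of $V^{1,0}$. The fibre of $\mathbb W$ is the irreducible representation of $\GL(V)$ with highest weight
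\[
\mu=(1,1,0,\dots,0,-1).
\]
Its highest weight vector has Hodge type $(0,3)$ before twisting, and so it lies in $\Gr_F^{-2}$. The tangent space of $S'$ is $\mathfrak n\oplus\mathfrak n'$. Here $\mathfrak n=\Hom(V^{1,0},V^{0,1})$, and $\mathfrak n'$ comes from the other archimedean places and acts trivially on $\Gr_F\mathcal W$.

The complexes
\begin{equation}\label{eq:koszul}
0\longrightarrow\Gr_F^p\mathcal W\longrightarrow\Gr_F^{p-1}\mathcal W\otimes\Omega^1_{S'}\longrightarrow\Gr_F^{p-2}\mathcal W\otimes\Omega^2_{S'}
\end{equation}
are, fibrewise, the graded pieces of the complex that computes the Lie algebra cohomology of $\mathfrak n\oplus\mathfrak n'$. Now $\mathfrak n$ is the nilradical of the maximal parabolic subalgebra attached to the $b$-th simple root $\gamma$. By Kostant's theorem \cite{Kos}, $H^0(\mathfrak n,\mathbb W)$ and $H^1(\mathfrak n,\mathbb W)$ are irreducible under the Levi factor, with highest weights
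\[
\mu\qquad\text{and}\qquad\mu-(\mu_b-\mu_{b+1}+1)\gamma .
\]
As $b\geq3$ and $a\geq2$, we have $\mu_b=\mu_{b+1}=0$. So these two groups lie in the graded pieces $p=-2$ and $p=-1$, respectively. The only other cohomology in degree one is $H^0(\mathfrak n,\mathbb W)\otimes(\mathfrak n')^\vee$, which also has $p=-1$. Hence \eqref{eq:koszul} is exact for all $p\geq0$.

On the universal cover of $S'(\C)$, lift $\nu$ to a holomorphic section of the bundle with fibres $H^3(\C(2))/F^0$, and let $\bar\nu$ be its image in $\mathcal W/F^0$. By Griffiths transversality, a local lift $\tilde\nu$ of $\bar\nu$ to $\mathcal W$ satisfies $\nabla\tilde\nu\in F^{-1}\otimes\Omega^1$. Suppose that $\nabla\tilde\nu\in F^{p-1}\otimes\Omega^1$ for some $p\geq0$. Its image in the middle term of \eqref{eq:koszul} is closed. By exactness, we can change $\tilde\nu$ by a section of $F^p$ so that $\nabla\tilde\nu\in F^p\otimes\Omega^1$. After finitely many steps, $\tilde\nu$ is flat.

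The first map in \eqref{eq:koszul} is injective for $p\geq0$, so $F^0$ has no non-zero flat sections. The flat local lifts are therefore unique, and they glue to a constant vector $m$. A deck transformation changes $\bar\nu$ by the value of a cocycle that represents $[\nu]$. By uniqueness, it changes $m$ by the same value. Hence the image of $[\nu]$ is the coboundary of $m$, as we wanted.
\end{proof}

\section{Proof of the main theorem}

We keep the notation of Section \ref{sec:normal}. It remains to find a multiplicative lattice.

\begin{lemma}\label{lem:lattice}
There is a multiplicative lattice $N\subset T$ such that $N\cap T_\fp$ has rank $a$ and $N\cap T_{\bar\fp}$ has rank $b$.
\end{lemma}

\begin{proof}
Choose a place of $\bar\Q\subset\C$ above $2$ that induces $\fp$ via $\tau$. As $E_\fp=\Q_2$, no other embedding induces $\fp$, and only $\bar\tau$ induces $\bar\fp$. An orthogonal basis of the Hermitian $E$-vector space $H_1(A_\C,\Q)$ determines a point $s\in S(\bar\Q)$ such that $A_s$ is isogenous to a product of $n$ abelian varieties with complex multiplication by $E$. Such varieties have potentially good reduction.

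Let $\mathcal S$ be the normalization in $K$ of the closure of the image of $S$ in the Siegel moduli scheme of level $3$ over $\OO_k[1/3]$. The action of $\OO_E$ extends to the abelian scheme over $\mathcal S$ by \cite[I.2.7]{FC}. At the chosen place, $s$ specializes to a closed point $x\in\mathcal S$. The $2$-divisible group $A_x[\fp^\infty]$ is geometrically isogenous to a product of groups of height one, so it is ordinary. Its dimension is the rank of the $\fp$-part of the Lie algebra, which is $a$. Thus its multiplicative part has height $a$. In the same way, the multiplicative part of $A_x[\bar\fp^\infty]$ has height $b$.

Let $v$ be a discrete valuation of $K$ that dominates $\OO_{\mathcal S,x}$. It satisfies condition \ref{case:b} of Section \ref{sec:local}, and the reduction of $A$ at $v$ is a base change of $A_x$. The associated lattice $N$ has the required properties.
\end{proof}

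\begin{proof}[Proof of Theorem \ref{thm:main}]
A very general member of $S$ is a base change of the generic fibre $A$. By Lemma \ref{lem:minimal}, it suffices to show that no $z\in\CH^2(A_{\bar K})$ represents an odd multiple of $\theta^2/2$.

Identify $T_{\bar\fp}$ with the dual of $T_\fp$. Let $\mathcal T$ be the set of primitive triples $(u,u',\psi)$ with $u,u'\in T_\fp$, $\psi\in T_{\bar\fp}$ and $\psi(u)=\psi(u')=0$. For such a triple, complete $u,u'$ to a basis of $\ker\psi$, and add a vector on which $\psi$ takes the value $1$. Since $n\geq4$, we can rescale one of the new basis vectors of $\ker\psi$ to prescribe the determinant. Hence $\SL(T_\fp)$ acts transitively on $\mathcal T$.

The lattice $N$ of Lemma \ref{lem:lattice} is saturated and isotropic, so it contains a triple from $\mathcal T$. Let $\omega_0\in W$ be its wedge product. Choose a symplectic basis of $T$ such that $e_1,\dots,e_n$ span $T_\fp$ and $f_1,\dots,f_n$ span $T_{\bar\fp}$. Then $\mathcal T$ contains the seven triples $t_\xi$, as well as
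\[
(e_1,e_2,f_3),\qquad(e_1,e_2,f_4),\qquad(e_1,e_2,f_3+f_4).
\]
By \eqref{eq:monodromy}, the hypotheses of Theorem \ref{thm:criterion} are satisfied. If $z$ existed, then $z-[-1]^*z$ would not be $W$-trivial, in contradiction with Proposition \ref{prop:normal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:factor}]
Suppose that $A\times B$ admits an isogeny of odd degree $d$ to a product of Jacobians $P$. Then multiplication by $d$ on $A$ factors through $P$. Integral Hodge classes in $H_2(P,\Z)$ are algebraic by \cite{BGF}. Pushing $\theta^{g-1}/(g-1)!$ to $P$ and back to $A$, we find that $d^2\theta^{g-1}/(g-1)!$ is algebraic. This contradicts Theorem \ref{thm:main}.

For the last assertion, take $E=\Q(\sqrt{-7},\sqrt{17})$. The prime $2$ splits completely in $E$, and the different is generated by $\sqrt{-119}$. The unit $\epsilon=4+\sqrt{17}$ has norm $-1$. So the Hermitian form $h=\langle1,1,1,\epsilon,\epsilon\rangle$ on $\OO_E^5$ is unimodular, and its signatures at the two archimedean places are $(5,0)$ and $(3,2)$. The alternating form $\operatorname{Tr}_{E/\Q}(h/\sqrt{-119})$ is unimodular as well. It defines a unitary family $S$ of dimension six with $g=10$, to which Theorem \ref{thm:main} applies. As $h$ is anisotropic, $S$ is projective.
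\end{proof}

\section{Abelian varieties over number fields}

We conclude by deducing Theorem \ref{thm:numberfield} and Corollary \ref{cor:cubic} from Theorem \ref{thm:criterion}.

\begin{proof}[Proof of Theorem \ref{thm:numberfield}]
Let $q$ be the given odd quadratic form on $T/2$. It is linear on every isotropic subspace, and it does not vanish identically on any Lagrangian subspace. By the second assumption, there is a multiplicative lattice $N$ of rank $g$. It therefore contains a primitive triple on which $q$ takes the values $(1,0,0)$. Let $\omega_0$ be its wedge product.

The stabilizer of $q$ in $\Sp(T)$ acts transitively on the primitive isotropic triples with values $(1,0,0)$. Modulo $2$, this is Witt's theorem. Moreover, two such triples that agree modulo $2$ can be completed to symplectic bases that agree modulo $2$.

Choose a symplectic basis such that $q$ is odd on $\langle e_1,f_1,e_2,f_2,e_3,f_3\rangle$, and take $x=e_3$ and $y=f_3$. Each of the ten trivectors in Theorem \ref{thm:criterion} belongs to a Lagrangian of this lattice of rank six, on which $q$ is a non-zero linear form. So each is the wedge product of a primitive isotropic triple with values $(1,0,0)$, and lies in $\Gamma\omega_0$. Let $W$ be the primitive part of $\bigwedge^3T\otimes\Q_2$. By Theorem \ref{thm:criterion}, no non-zero multiple of $z-[-1]^*z$ is $W$-trivial.

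It remains to see that an algebraically trivial cycle $\delta$ is $W$-trivial. Such a cycle is the image, under a correspondence, of a divisor of degree zero on a smooth projective curve $C$. Its Abel--Jacobi class with values in $W^\vee$ therefore factors through the induced map $H^1(C_{\bar\Q},\Q_2(1))\to W^\vee$. This map is zero or surjective, since $W^\vee$ is irreducible under every open subgroup of $G_K$. It comes from a morphism of Hodge structures
\[
H^1(C_\C,\Q(-1))\longrightarrow H^3(A_\C,\Q)/\theta\cup H^1(A_\C,\Q),
\]
and the target has $h^{3,0}\neq0$. So the map is not surjective, and hence is zero. The final assertion of the theorem follows from Lemma \ref{lem:minimal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cubic}]
Let $U$ be the space of smooth cubic forms in five variables. The intermediate Jacobians form a principally polarized abelian scheme over $U$ that is defined over $\Q$, see \cite{Del}. By \cite{Bea}, its geometric monodromy group is the stabilizer in $\Sp_{10}(\Z)$ of an odd quadratic form. By \cite[\S10.6]{Ser1}, the $2$-adic Galois image at every point of $U(\Q)$ outside a thin set equals the generic one. Such points satisfy the first assumption of Theorem \ref{thm:numberfield}, and they are dense in $U(\Q_p)$ for every prime $p$, see \cite[\S3.5]{Ser2}.

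An abelian variety over $\Q_p$ has potentially totally multiplicative reduction if and only if its moduli point reduces to the zero-dimensional stratum of the minimal compactification \cite[V.2]{FC}. This defines an open subset of $U(\Q_p)$. We claim that it is non-empty for large $p$. Take a general line over $\Q$ through the Segre cubic. Along this line the intermediate Jacobian degenerates to a torus \cite{Gwe}. The moduli map from the line to the minimal compactification extends over $\Z[1/M]$ for some $M$. If $p\nmid M$, then the smooth members that are congruent to the Segre cubic modulo $p$ lie in the open subset, which proves the claim.

For a large odd prime $p$, the points of $U(\Q)$ that satisfy both assumptions of Theorem \ref{thm:numberfield} are thus dense in a non-empty open subset of $U(\Q_p)$. In particular, they are Zariski dense. If $X$ is one of them and $X_\C$ is stably rational, then $\theta^4/4!$ is algebraic on the intermediate Jacobian by \cite{Voi17}. We conclude by Lemma \ref{lem:minimal} and Theorem \ref{thm:numberfield}.
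\end{proof}

\end{document}
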